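\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newcommand{\ud}{{\rm d}}
\newcommand{\ui}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\vB}{\boldsymbol{B}}
\newcommand{\vsig}{\boldsymbol{\sigma}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SU}{SU}
\newtheorem*{theorem}{Theorem}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE\bf Quantum cat maps with spin 1/2\\[1ex] beyond the diagonal approximation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
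We compute the first two terms of the spectral form factor of perturbed quantum cat maps with spin 1/2. The magnetic field is fixed, and the average is taken over a small smooth random kick. For times $n$ between $(\log N)^2$ and a small power of the inverse Planck constant $N$ we prove that the form factor equals $\tau/2+\tau^2/4+O(N^{-2-\eps})$, where $\tau=n/N$. This agrees with the circular symplectic ensemble (CSE). The second term comes from Sieber--Richter pairs of periodic orbits, and all other off-diagonal pairs are shown to be negligible. Without spin, the same proof gives the corresponding term of the orthogonal ensemble.\\[1ex]
{\small MSC numbers: 81Q50, 81Q20, 37D20}

\section{Introduction}

According to the conjecture of Bohigas, Giannoni and Schmit \cite{BGS}, a chaotic quantum system with half-integer spin and time-reversal symmetry should have the spectral statistics of the CSE. At a fraction $\tau<1$ of the Heisenberg time, the predicted form factor is
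\begin{equation}\label{CSE}
K_2^{\rm CSE}(\tau)=\frac\tau2-\frac\tau4\log(1-\tau)=\frac\tau2+\frac{\tau^2}4+\dots
\end{equation}
Keppeler, Marklof and Mezzadri \cite{KMM} studied this prediction for a perturbed cat map coupled to a precessing spin. They derived a trace formula for fixed times and obtained the term $\tau/2$ from the diagonal approximation \cite{HO,Berry,BK}. In doing so they assumed that the trace formula holds at long times, and that pairs of orbits not related by a symmetry can be discarded.

The term of order $\tau^2$ is attributed to the pairs found by Sieber and Richter \cite{SR}, in which one orbit is obtained from the other by reversing a loop between two nearly antiparallel stretches. Their calculation has been extended to general hyperbolic systems \cite{Sp,TR,Mu}, to quantum graphs \cite{BSW,BH}, to spin 1/2 \cite{Heu}, and to all orders \cite{MHBHA,Braun}. For hyperbolic surfaces the partner orbits have been constructed rigorously \cite{HK}. For smooth systems these works select a family of pairs and do not estimate the others. Rigorous results on the quantum side concern logarithmic times. Faure \cite{Faure} proved a trace formula for Anosov maps for $n\le C\log N$. Gossart \cite{Gos} and Moy \cite{Moy1,Moy2} used random perturbations to justify the diagonal approximation for $n\le c\log N$, for transfer operators and for Schr\"odinger operators respectively.

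We shall prove both terms in \eqref{CSE} for the model of \cite{KMM}, averaged over the kick, up to times that are a power of $N$ (section \ref{model}). To our knowledge this is the first proof of an off-diagonal term in the quantum form factor of a smooth chaotic system.

The idea is that the derivative of an action with respect to the kick is a sum over the positions on the orbit. Two orbits can therefore interfere on average only if they visit nearly the same positions. Apart from a set of pairs of total weight $o(1/N)$, this forces them to be symmetric images or Sieber--Richter partners. That only pairs which are robust under perturbations should matter has been argued heuristically, see e.g.\ \cite{GO}.

In section \ref{orbits} we describe periodic orbits and their partners. Section \ref{stf} contains a trace formula for long times, and section \ref{returns} an estimate for close returns. The diagonal and Sieber--Richter terms are evaluated in section \ref{formf}, and the remaining pairs are removed in sections \ref{average} and \ref{classify}. In the appendix we show that the condition on the magnetic field proposed in \cite{KMM} gives the required equidistribution of the spin.

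\section{Maps with spin and random kicks}\label{model}

Write $\ee(x)=\exp(2\pi\ui x)$. The cat map $\left(\begin{smallmatrix}2&3\\1&2\end{smallmatrix}\right)$, perturbed by a kick with potential $V$, is quantized by the matrix \cite{BdM}
\begin{equation}
U_N(Q,Q')=(\ui N)^{-1/2}\,\ee\Big(\frac{Q^2-QQ'+Q'^2}{N}+\frac N2V\big(\tfrac QN\big)+\frac N2V\big(\tfrac {Q'}N\big)\Big),\qquad Q,Q'\bmod N.
\end{equation}
The map with spin is $U=U_{\rm s}(U_N\otimes 1_2)U_{\rm s}$, where $U_{\rm s}$ is multiplication by $\exp(\frac\ui2\vsig\cdot\vB(Q/N))$. We put $g(x)=\exp(\ui\vsig\cdot\vB(x))$ and assume that
\begin{itemize}
\item[(B)] $\vB:\T\to\R^3$ is an odd trigonometric polynomial with linearly independent components.
\end{itemize}
An example is the field $(\sin2\pi x,\sin4\pi x,\sin6\pi x)$ of \cite{KMM}. The kick is even,
\begin{equation}
V(x)=\sum_{m\ge1}(\bar v_m+\beta_m\xi_m)\cos2\pi mx .
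\end{equation}
The $\xi_m$ are independent, with a common density $\varrho$ supported in $[-1,1]$. We assume that $\varrho$ is of Gevrey class, $|\varrho^{(j)}|\le C^{j+1}j!^2$. The real numbers $\bar v_m$ and $\beta_m\ge 0$ may depend on $N$. They are required to satisfy
\begin{itemize}
\item[(V)] $|\bar v_m|+\beta_m\le\kappa\, m^{-10/\eps}$ for all $m$, and $\beta_m\ge N^{-\eps}$ for $m\le K$.
\end{itemize}

\begin{theorem}
There is an absolute constant $\eps>0$ with the following property. For every field satisfying {\rm(B)} there is $\kappa>0$ such that, under {\rm(V)} and uniformly for $(\log N)^2\le n\le K^\eps$,
\begin{align}
\E\,|\Tr U^n|^2&=2n+\frac{n^2}{N}+O(N^{-1-\eps}),\label{main}\\
\E\,|\Tr U_N^n|^2&=4n-\frac{8n^2}{N}+O(N^{-1-\eps}).\label{main0}
\end{align}
\end{theorem}

Because of Kramers' degeneracy the form factor is $K_2=|\Tr U^n|^2/4N$. Thus \eqref{main} says that
\begin{equation}
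\E K_2(\tau,N)=\frac\tau2+\frac{\tau^2}4+O(N^{-2-\eps}),\qquad\tau=\frac nN .
\end{equation}
Without spin the spectrum splits into two parity classes of size about $N/2$. Eq.~\eqref{main0} is the value for two independent COE matrices of that size, each with form factor $2\tau-2\tau^2+\dots$

If $\beta_m=\kappa m^{-r}$ with $r\ge10/\eps$, the random classical map does not depend on $N$, and the theorem covers $n\le cN^{\eps^2/r}$. If $\beta_m=\kappa m^{-10/\eps-\log m}$, the map is $C^\infty$ and the range is $n\le\exp(c\sqrt{\log N})$. If $\beta_m=\frac\kappa2 N^{-\eps/2}m^{-10/\eps}$, the range is again a power of $N$. In this last case the classical limit is deterministic, and for $\bar v_m=0$ it is the linear cat map. The theorem does not cover fixed $\tau>0$, large kicks, or an individual kick such as $V=0$.

From now on $\eps$ is small, $\kappa$ is small in terms of $\eps$ and $\vB$, and $N$ is large. Constants in exponents or in front of $\eps$ are absolute. Note that $(\log N)^{2/\eps}\le K\le N^\eps$.

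Removing the modes $m>N^\eps$ from $V$ changes $U$ by $O(N^{\eps-9})$ in norm, and hence changes $|\Tr U^n|^2$ by $O(N^{-6})$. We therefore assume that $V$ has degree at most $N^\eps$. Its first six derivatives are then $O(\kappa)$ in the strip $|{\rm Im}\,x|\le N^{-\eps}$.

\section{Periodic orbits and their symmetries}\label{orbits}

A classical trajectory is a sequence of positions $x_t\in\T$ with
\begin{equation}\label{eom}
x_{t+1}+x_{t-1}=F(x_t),\qquad F(x)=4x+V'(x).
\end{equation}
The invariant area is $\ud x_0\,\ud x_1$. As long as two trajectories are close, their difference satisfies
\begin{equation}\label{lin}
D_{t+1}+D_{t-1}=(4+O(\kappa))D_t .
\end{equation}
Put $\lambda=2+\sqrt3$, $\lambda_\pm=\lambda^{1\pm\eps}$ and $H=\log_\lambda N$. We use the following consequences of \eqref{lin} without further comment. The sequence $|D_t|$ is convex. Beyond a bounded distance from its minimum, $D_t$ has constant sign on each side and grows outwards by a factor in $[\lambda_-,\lambda_+]$ per step. Two periodic orbits that are close at all times coincide.

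For $m\in\Z^n$ and cyclic indices let
\begin{equation}
\Phi_m(x)=\sum_{t=1}^n\big(2x_t^2-x_tx_{t+1}+V(x_t)-m_tx_t\big),\qquad x\in\R^n .
\end{equation}
The Hessian $\cH$ has entries $F'(x_t)$ on the diagonal and $-1$ next to it. It is positive, and the entries of its inverse decay like $\lambda_-^{-j}$ at distance $j$ from the diagonal. Let $\cH_0$ be its value for $V=0$.

The minima $q$ of the functions $\Phi_m$, $m\in\Z^n/\cH_0\Z^n$, are exactly the $n$-periodic solutions of \eqref{eom}. We call them orbits, without identifying time shifts. Their number is at most $\lambda^n$, and the label $m$ allows us to follow them as $V$ varies. The action and the weight of $q$ are
\begin{equation}
S(q)=\Phi_m(q)\bmod 1,\qquad P(q)=\frac1{\det\cH(q)}=\frac1{|\det(M_q-1)|},
\end{equation}
where $M_q$ is the monodromy matrix and the last equality is Hill's formula \cite{MM}. Both are invariant under the group $\cG$ of the $4n$ transformations $q_t\mapsto\pm q_{a\pm t}$.

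For an interval $I$ of times let $d_I$ and $\check d_I$ be the time-ordered products of $g(q_t)$ and of $g(-q_t)=g(q_t)^{-1}$ over $I$. The spin weight $w(q)=\tr g(q_n)\cdots g(q_1)$ is real. It is invariant under shifts and under $q_t\mapsto-q_{-t}$, so its average over $\cG$ is
\begin{equation}
\bar w(q)=\tfrac12\big(w(q)+w(-q)\big).
\end{equation}
If $\cQ(d,\check d)$ is a homogeneous quadratic polynomial in the matrix entries, $\langle\cQ\rangle$ denotes its Haar average over $\SU(2)^2$. The choice $\cQ=\det d=1$ is included. The following sum rules are proved in the appendix.

\begin{claim}\label{sumrule}
Let $f$ be bounded by $N^{10}$, with Lipschitz constant at most $N^{10}$ in the maximum norm. For $j\le 2n/3$ and $I=(j,n)$,
\begin{equation}\label{sr1}
\sum_qP(q)f(q_0,\dots,q_j)\,\cQ(d_I,\check d_I)=\langle\cQ\rangle\int f(x_0,\dots,x_j)\,\ud x_0\ud x_1+O(N^{-10}).
\end{equation}
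For $j\ge n/3$ and $I=(1,j)$,
\begin{equation}\label{sr2}
\int f(x_0,x_1,x_j,x_{j+1})\,\cQ(d_I,\check d_I)\,\ud x_0\ud x_1=\langle\cQ\rangle\int_{\T^4}f+O(N^{-10}).
\end{equation}
\end{claim}

We now turn to partner orbits. The unstable and stable slopes are given by the continued fractions
\[
\lambda^u_t=F'(q_t)-1/\lambda^u_{t-1},\qquad \lambda^s_t=1/(F'(q_{t+1})-\lambda^s_{t+1}).
\]
They are Lipschitz functions of $(q_t,q_{t+1})$, because $\lambda_+<\lambda_-^2$. Put $\Lambda_t=\lambda_t^u-\lambda_t^s$.

Fix an integer $c$ and a sign $\omega$, and consider the reflected orbit $\hat q_t=\omega q_{c-t}$. The reflection fixes the two \emph{folds} $(c-n)/2$ and $c/2$. For $t$ between the folds let $t^*=c-t$. We call $(t,t^*)$ the inner arc and its complement modulo $n$ the outer arc. Let $y_t\in(-\frac12,\frac12]$ represent $q_t-\hat q_t$, and put
\begin{equation}
r_t=|y_t|+|y_{t+1}|,\qquad u_t=y_{t+1}-\lambda^s_ty_t,\qquad s_t=y_{t+1}-\lambda_t^uy_t .
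\end{equation}
A stretch on which $y_t$ is small is called an \emph{encounter}. Along it
\begin{equation}\label{us}
u_{t+1}=u_t/\lambda^s_t+O(r_t^2),\qquad s_{t+1}=s_t/\lambda^u_t+O(r_t^2).
\end{equation}
Let $\tilde q$ be equal to $\hat q$ on the inner arc and to $q$ on the outer arc. The action formula in the next claim is the analogue for our maps of that in \cite{Sp,TR}.

\begin{claim}\label{partner}
Suppose that $r_t\le\eta$, with $\eta$ small, and that both arcs are longer than $\log_{\lambda_-}(1/\eta)$. Then there is a unique orbit $q^*$ uniformly close to $\tilde q$. It satisfies $\sum_j|q^*_j-\tilde q_j|=O(\eta)$ and, omitting the index $t$ on $u,s,\Lambda$,
\begin{gather}
q^*_t=q_t-\frac u\Lambda+O(\eta^2),\qquad \omega q^*_{t^*}=\omega q_{t^*}+\frac u\Lambda+O(\eta^2),\label{shift}\\
S(q)-S(q^*)=\frac{su}{\Lambda}+O(\eta^3),\qquad \frac{P(q^*)}{P(q)}=1+O(\eta).\label{dS}
\end{gather}
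\end{claim}

\begin{proof}
Choose lifts for which $y_t$ and $y_{t+1}$ are the real differences, and reflect the label $m$ on the inner arc to obtain $\tilde m$. Only two terms of $\Phi$ change, and
\begin{equation}\label{exact}
\Phi_{\tilde m}(\tilde q)-\Phi_m(q)=y_ty_{t+1}.
\end{equation}
The gradient of $\Phi_{\tilde m}$ at $\tilde q$ equals $(y_{t+1},-y_t)$ at the sites $(t,t+1)$ and $-\omega(y_{t+1},-y_t)$ at $(t^*,t^*-1)$. It vanishes elsewhere. Let $q^*$ be the minimum of $\Phi_{\tilde m}$.

At both pairs of sites the block of $\cH(\tilde q)^{-1}$ is
\[
\frac1\Lambda\begin{pmatrix}1&\lambda^s\\ \lambda^s&\lambda^u\lambda^s\end{pmatrix}+O(\eta),
\]
and the entries between the two pairs are $O(\eta)$. One Newton step gives \eqref{shift}, and also
\[
S(q^*)-S(q)=y_ty_{t+1}-\frac{y_{t+1}^2-2\lambda^sy_ty_{t+1}+\lambda^u\lambda^sy_t^2}{\Lambda}+O(\eta^3)=-\frac{su}\Lambda+O(\eta^3).
\]

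Replacing $q^*$ by $\tilde q$ changes $\det\cH$ by a factor $1+O(\eta)$. To compare $\tilde q$ with $q$, take the Schur complement onto the sites $t,t^*$. Reversing the inner arc only exchanges its two diagonal contributions, and both equal $-\lambda^s_t+O(\eta)$.
\end{proof}

All admissible times $t$ in one encounter give the same partner $q^*$.

\section{Semiclassical trace formula}\label{stf}

Multiplying out the matrices gives
\begin{equation}
\Tr U^n=(\ui N)^{-n/2}\sum_{Q\in(\Z/N\Z)^n}\ee\big(N\Phi_0(Q/N)\big)\,w(Q/N).
\end{equation}
As in \cite{Kea,BdM} we apply Poisson summation, but we keep track of the dependence on $n$. We shall also need complex kicks, taken from the polydiscs
\[
\cD(V,h)=\Big\{V+\sum_{m\le K}z_m\cos2\pi mx:\ |z_m|\le h\Big\}.
\]
On $\cD(V,N^{-6\eps})$ the added term is $O(N^{-2\eps})$ in $C^3$. By the contraction principle, the orbits and their slopes extend holomorphically to this polydisc, and the positions move by $O(N^{-2\eps})$.

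\begin{claim}\label{trace}
We have
\begin{equation}\label{tf}
\Tr U^n=\sum_qb(q)\,\ee(NS(q))+O\big(\exp(-N^{1/20})\big),
\end{equation}
where $b$ is invariant under $\cG$ and
\begin{equation}\label{amp}
b(q)=P(q)^{1/2}\Big(\bar w(q)+\frac{\ui}{N}\,w_1(q)+O(n^CN^{-3/2})\Big)
\end{equation}
with a real $w_1=O(n^C)$. Each $b(q)$ is holomorphic and bounded by $C^n$ on $\cD(V,N^{-6\eps})$. The same holds for $U_N$, with $w=1$.
\end{claim}

\begin{proof}
Let $\eta=N^{-0.45}$. Let $\Gamma$ consist of the segment $\Gamma_0=(1+\ui)[-\eta,\eta]$ and of the two horizontal half-lines that continue it outwards. We first show that
\begin{equation}\label{poisson}
\Tr U^n=(N/\ui)^{n/2}\sum_{m\in\Z^n/\cH_0\Z^n}\int_{\Gamma^n}\ee\big(N\Phi_m(q+\zeta)\big)\,w(q+\zeta)\,\ud\zeta ,
\end{equation}
where $q$ is the minimum of $\Phi_m$. Expand the entire periodic function $\ee(N\sum_t V(x_t))\,w(x)$ in a Fourier series, which converges uniformly in every strip. For each term, \eqref{poisson} is the reciprocity law for Gauss sums, with the Fresnel integrals moved to $q+\Gamma^n$.

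Write $\zeta_t=\alpha_t+\ui\alpha_t'$, so that $\alpha_t'$ is a non-decreasing function of $\alpha_t$. Then
\[
{\rm Im}\big(\Phi_m(q+\zeta)-\Phi_m(q)\big)\ge(2-C\kappa)\sum_t\alpha_t\alpha_t'+\sum_t(\alpha_t-\alpha_{t+1})(\alpha'_t-\alpha'_{t+1})\ge\sum_t\alpha_t\alpha'_t .
\]
The complement of $\Gamma_0^n$ therefore contributes at most $C^n\exp(-cN\eta^2)$, even after summation over $m$. Define
\[
a(q)=(N/\ui)^{n/2}\int_{\Gamma_0^n}\ee\big(N[\Phi_m(q+\zeta)-\Phi_m(q)]\big)\,w(q+\zeta)\,\ud\zeta ,
\]
and let $b$ be the average of $a$ over $\cG$. This gives \eqref{tf}. The integral is holomorphic in $V$, and a Gaussian majorant bounds it by $C^n$.

For real $V$ the quadratic part of the phase gives the positive weight $\exp(-2\pi N\alpha\cdot\cH\alpha)$. Including the prefactor, its integral is $P(q)^{1/2}$. The rest of the exponent is $O(nN\eta^3)=o(1)$, so we may expand in $N^{-1/2}$ under this weight. The terms of order $N^{-1/2}$ are odd in $\alpha$ and drop out. Those of order $N^{-1}$ are real multiples of monomials of the types $\zeta^2$, $\ui N\zeta^4$ and $N^2\zeta^6$, all of which are purely imaginary on $\Gamma_0^n$. The remainder is $O(n^CN^{-3/2})$.
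\end{proof}

The correction $\ui w_1/N$ is as large as the effect we want to compute. Since it is imaginary, it drops out of $|b(q)|^2$.

\section{Close returns}\label{returns}

Let $\|x\|$ denote the distance to the nearest integer. We use the scales
\begin{equation}
\rho=K^{-1/3},\qquad\rho_1=\rho/4n,\qquad\rho_2=K^{-2/5},\qquad p=\lceil\log_\lambda(1/\rho)\rceil .
\end{equation}
They satisfy $N^{-\eps}\ll\rho_2\ll\rho_1$ and $n\le\lambda^{3\eps p}$.

A \emph{relation} on an orbit $q$ is one of the inequalities
\begin{equation}\label{rel}
\|2q_i\|\le\rho,\qquad\|q_i\pm q_j\|\le\rho,\qquad\|\omega_1q_i+\omega_2q_k-F(q_j)\|\le\rho,
\end{equation}
with distinct indices in $\{1,\dots,n\}$ and signs $\omega_1,\omega_2$. In the last type we exclude the cases in which $(\omega_1,i)$ or $(\omega_2,k)$ equals $(+,j\pm1\bmod n)$. Let $L(q)$ be the number of times that occur as the largest index of a relation.

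\begin{claim}\label{large}
For all $l\ge0$ we have $\sum_{L(q)\ge l}P(q)\le N^{\eps}\lambda^{-(1-C\eps)l}$.
\end{claim}

\begin{proof}
Consider the trajectories that stay within $\rho$ of $q$ for $1\le t\le n$. Parametrizing them by $(x_1,x_n)$ shows that they fill an area of at least $c\rho^2P(q)$. These sets are disjoint for different $q$, and on them the relations of $q$ hold with $C\rho$ in place of $\rho$.

If $L(q)\ge l$, there are $k=\lceil l/p\rceil$ relations whose largest indices $t_1<\dots<t_k$ differ by at least $p$. There are at most $(8n^3)^k$ choices for them. It is enough to bound the area by $C(C\lambda_-^{-p})^k$ for each choice.

Fibre the torus by segments parallel to the unstable direction of the linear map. Along such a segment the derivatives satisfy $\dot x_{t+1}/\dot x_t\in[\lambda_-,\lambda_+]$. They have bounded distortion on the \emph{$t$-cells}, the intervals on which $x_t$ increases by one.

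If $t$ is the largest index of a relation, the expression in \eqref{rel} has derivative comparable to $\dot x_t$. This is clear for the first two types. For the third it follows from $4>2/\lambda$ if $t=j$, and from $1>1/\lambda+4/\lambda^2$ if $t\ge j+2$. If $t=j+1$, the two leading terms have the same sign, by our exclusion.

Within a $t_i$-cell, the $i$th relation therefore holds on boundedly many intervals of relative length $O(\rho)$. These are covered by $t_{i+1}$-cells of total relative length $O(\lambda_-^{-p})$. Induction on $i$ completes the proof.
\end{proof}

Now mark in $[0,\frac12]$ the $n$ points $\|q_t\|$ and the two end points. Split them into \emph{clusters} at all gaps longer than $\rho_1$, and put
\begin{equation}
\nu(q)=\sum_{\rm clusters}(\text{size}-1).
\end{equation}
A time is \emph{isolated} if its cluster has size one, and \emph{crowded} otherwise. There are at most $2\nu(q)$ crowded times. Clusters have diameter at most $\rho/4$, so $\nu(q)\le L(q)$.

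\section{Semiclassical analysis of two-point correlations}\label{formf}

By \eqref{tf}, up to a negligible error, $|\Tr U^n|^2$ is the sum over all pairs of orbits of
\begin{equation}
T(q,q')=b(q)\overline{b(q')}\,\ee\big(N(S(q)-S(q'))\big).
\end{equation}
We extract the Sieber--Richter pairs with smooth weights that add up to one along each encounter.

Let $\ell=N^{-0.49}$. Let $\chi$ be a Gevrey function with values in $[0,1]$, equal to one on $[-1,1]$ and supported in $[-2,2]$. For $c=0,\dots,n-1$ and $\omega=\pm1$, consider the times $t$ between the folds that are at distance at least $0.4H$ from both. Let $t_0=\lfloor c/2-n/4\rfloor$ be the middle one, and define
\begin{equation}\label{W}
\begin{aligned}
W^+_t&=\big[\chi(u_t/\ell)-\chi(u_{t+1}/\ell)\big]\chi(s_t/\ell)&&(t\ge t_0),\\
W^-_t&=\big[\chi(s_t/\ell)-\chi(s_{t-1}/\ell)\big]\chi(u_t/\ell)&&(t\le t_0),\\
W^0_{t}&=-\chi(u_{t}/\ell)\chi(s_{t}/\ell)&&(t=t_0).
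\end{aligned}
\end{equation}
Each weight is set to zero unless $r_t\le\ell^{3/4}$. By \eqref{us}, a non-zero weight has $r_t\le C\ell$ and hence determines a partner $q^*$. Moreover $|u_t|\asymp\ell$ if $W^+_t\ne0$, and $|s_t|\asymp\ell$ if $W_t^-\ne0$.

Suppose that an encounter ends before reaching either fold, and that $s_tu_t=o(\ell^2)$ wherever $r_t\le\ell^{3/4}$. Then the factor after each non-zero bracket equals one, and the sums over $t$ telescope. If $r_{t_0}\le\ell^{3/4}$ within this encounter, its total weight is
\begin{equation}\label{one}
\chi(u_{t_0}/\ell)+\chi(s_{t_0}/\ell)-\chi(u_{t_0}/\ell)\chi(s_{t_0}/\ell)=1 .
\end{equation}
Otherwise either the $W^+$ or the $W^-$ alone add up to one.

Let $\sum_W$ denote the sum over all weights \eqref{W}, for all $c$ and $\omega$. We put
\begin{equation}\label{Theta}
\Theta(q,q')=1-\sum_{\gamma\in\cG}1_{q'=\gamma q}-\sum_{\gamma\in\cG}\sum_WW(q)\,1_{q'=\gamma q^*}=O(n^3).
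\end{equation}
Then, identically,
\begin{equation}\label{split}
\sum_{q,q'}T=4n\sum_q|b(q)|^2+4n\sum_W\sum_qW(q)\,T(q,q^*)+\sum_{q,q'}\Theta\, T .
\end{equation}
The first two terms can be evaluated for every fixed $V$.

By \eqref{amp} and \eqref{sr1} we have
\[
\sum_q|b(q)|^2=\tfrac14\big\langle(\tr d+\tr\check d)^2\big\rangle+O(n^CN^{-3/2})=\tfrac12+O(n^CN^{-3/2}).
\]
The first term in \eqref{split} is therefore $2n+O(N^{-1.4})$.

Consider next a single weight $W$. If $r_t\le C\ell$, then $|y_j|\le\rho_1/2$ for $|j-t|\le0.4H$, so that $\nu(q)\ge0.8H-2$. By claim \ref{large} these orbits have total weight $O(N^{-0.79})$. By \eqref{sr1} the same bound holds for the corresponding area. Claims \ref{partner} and \ref{trace} now give
\begin{equation}\label{IW}
\sum_qW\,T(q,q^*)=\sum_qP(q)\,W\,\bar w(q)\bar w(\tilde q)\,\ee\Big(\frac{Nsu}\Lambda\Big)+O(N^{-0.79}N\ell^3).
\end{equation}
The error is $O(N^{-1.26})$.

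\emph{The weights $W^\pm$ do not contribute.} For $W_t^+$ the outer arc is long. We apply \eqref{sr1} to it and obtain an integral over trajectory segments $x_t,\dots,x_{t^*}$. Use the end points $x_t$ and $x_{t^*}$, the latter lifted to $\R$, as coordinates. Fix $x_t$, and let $x_{t^*}$ run through an interval on which $|y_t|\le C\ell$ and which meets the support of $W_t^+$.

On this interval the Jacobian, the slopes and the spin factor are constant up to $O(\ell)$, the Jacobian in the relative sense. The derivative $\partial x_{t+1}/\partial x_{t^*}$ is $O(\ell)$, since the inner arc has length at least $0.8H-1$. The derivative $\partial x_{t^*-1}/\partial x_{t^*}$ is the continued fraction for $\lambda^s_t$, evaluated along the reflected stretch, and so equals $\lambda_t^s+O(\ell)$.

It follows that $\partial y_{t+1}/\partial y_t=\lambda^s_t+O(\ell)$. Hence $u$ is constant up to $O(\ell^2)$, while $s=u-\Lambda y_t$ runs through the support of $\chi(s/\ell)$. Up to an error of the same size as in \eqref{IW}, we are left with the factor
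\[
\int\chi(s/\ell)\,\ee(Nsu/\Lambda)\,\ud s=O(N^{-\infty}),
\]
because $|u|\asymp\ell$ and $N\ell^2=N^{0.02}$. For $W_t^-$ we exchange the two arcs, and $s$ with $u$.

\emph{The weight $W^0$ gives the correction.} Here both arcs are long. By \eqref{sr1} and \eqref{sr2} the points $(q_t,q_{t+1})$ and $(q_{t^*},q_{t^*-1})$ become independent and uniformly distributed, and the spin matrices of the two arcs become independent and Haar distributed. Since $\ud y_t\,\ud y_{t+1}=\ud s\,\ud u/\Lambda$, the orbital factor is
\begin{equation}
-\iint\chi(s/\ell)\chi(u/\ell)\,\ee\Big(\frac{Nsu}\Lambda\Big)\frac{\ud s\,\ud u}\Lambda=-\frac1N+O(N^{-\infty}).
\end{equation}

To find the spin factor, let $d,\check d$ be the matrices of the inner arc. In passing from $q$ to $\tilde q$ they are replaced by $d^{-1},\check d^{-1}$ if $\omega=-1$, and by $\check d^{-1},d^{-1}$ if $\omega=+1$. Averaging over the outer arc by means of $\int\tr(kX)\tr(kY)\,\ud k=\frac12\tr XY^{-1}$, for $X,Y\in\SU(2)$, we find
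\begin{equation}
\langle\bar w(q)\bar w(\tilde q)\rangle=
\begin{cases}
\frac18\langle\tr d^2+\tr\check d^2\rangle=-\frac14,&\omega=-1,\\[.5ex]
\frac14\langle\tr d\check d\rangle=0,&\omega=+1 .
\end{cases}
\end{equation}
Relative to the diagonal value $\frac12$, the first line is Heusler's factor $-\frac12$ \cite{Heu}.

There are $n$ values of $c$ and $O(n^2)$ weights. The second term in \eqref{split} is thus
\[
4n\cdot n\cdot\frac1{4N}+O(n^3N^{-1.26})=\frac{n^2}N+O(N^{-1.2}).
\]
Without spin $\bar w=1$ and both signs $\omega$ contribute, so the two terms are $4n$ and $-8n^2/N$. The theorem is therefore reduced to the estimate
\begin{equation}\label{rest}
\E\sum_{q,q'}\Theta(q,q')\,T(q,q')=O(N^{-1-\eps}).
\end{equation}

\section{Averaging over the kick}\label{average}

We condition on the $\xi_m$ with $m>K$. A \emph{test function} is a real cosine polynomial $f$ of degree at most $K$ with bounded coefficients. Since orbits are critical points of $\Phi_m$, the derivative of $\Delta S=S(q')-S(q)$ in the direction $f$ is
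\begin{equation}\label{deriv}
\partial_f\Delta S=\sum_t\big(f(q'_t)-f(q_t)\big).
\end{equation}
We call a pair \emph{oscillatory at $V$ on the scale $h$} if there are a test function $f$ and a real number $A$ such that
\begin{equation}\label{osc}
|A|h\ge N^{-1+10\eps},\qquad|\partial_f\Delta S-A|\le|A|/2\quad\text{on }\cD(V,h).
\end{equation}
The two scales we need are $h_1=N^{-20\eps}$ and $h_2=N^{-0.4}$.

First we record a stability property. Suppose that the difference of two orbits satisfies $|D_t|+|D_{t+1}|\le r$ at $V$, where $r\ge1/N$. Then their lifts obey the same equations for $\log_{\lambda_+}(1/r)-C$ steps on either side of $t$. This remains true when $V$ varies, because the labels are fixed. By \eqref{lin} and Cauchy's estimate,
\begin{equation}\label{stable}
D_t,\ D_{t+1}\ \text{ are }O(N^{2\eps}r)\text{ on }\cD(V,N^{-6\eps}),\text{ and vary by }o(r)\text{ on }\cD(V,h_1).
\end{equation}

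\begin{claim}\label{discard}
Up to $O(N^{-\infty})$, the left-hand side of \eqref{rest} is bounded by
\begin{equation}\label{surv}
Cn^3\sup_V\sum\big(P(q)P(q')\big)^{1/2}.
\end{equation}
The sum runs over the pairs with $\Theta\ne0$ that are not oscillatory at $V$ on either scale.
\end{claim}

\begin{proof}
Fix a pair. In the space of the first $K$ coefficients of $V$, insert a product Gevrey partition of unity subordinate to cubes of side $h/10$, with $h=h_1$. Suppose that the pair is oscillatory at some point of a cube. We then integrate over this cube along lines in the direction $f$, normalized to have largest coefficient one.

Along such a line the amplitude, i.e.\ the product of the density, the cut-offs, $\Theta$ and $b(q)\overline{b(q')}$, has $j$th derivative at most
\[
C^nN^K(CK/h)^jj!^2 .
\]
For the amplitudes $b$ this follows from claim \ref{trace}. For $\Theta$ it follows from \eqref{stable}: if a weight is non-zero somewhere in the cube, then the arguments of $\chi$ in it are bounded and holomorphic on the polydisc, and the label of $q^*$ is constant there.

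Take $\Delta S/A$ as the variable of integration. By \eqref{osc} this preserves the form of the derivative bounds. Integrating by parts $j\asymp(N|A|h/K)^{1/2}$ times gains a factor $\exp(-cj)\le\exp(-K^3)$. This is negligible even after summation over all cubes and over the at most $\lambda^{2n}$ pairs.

On the remaining cubes we insert a second partition, with $h=h_2$, and repeat the argument. What is left is bounded in absolute value using \eqref{amp}.
\end{proof}

Fix $V$ from now on. For $f=\cos2\pi mx$ with $m\le K$, the expression \eqref{deriv} varies by $O(nK^3h_2)$ on $\cD(V,h_2)$. Hence every pair in \eqref{surv} satisfies
\begin{equation}\label{matched}
\Big|\sum_t\big(\cos2\pi mq'_t-\cos2\pi mq_t\big)\Big|\le N^{-0.3},\qquad m\le K .
\end{equation}
We call a pair with this property \emph{matched}.

To exploit \eqref{matched} we convolve with the normalized kernel $\cos^{2K}\pi x$, whose mass outside $\|x\|\le\rho_2/4$ is $O(N^{-\infty})$. Convolving the indicator functions of the sets $\|x\|\le a$ shows that the order statistics of the $\|q_t\|$ and of the $\|q'_t\|$ differ by at most $\rho_2$. There are thus a permutation $\pi$ and signs $\omega_t$ with
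\begin{equation}\label{perm}
\|q'_t-\omega_tq_{\pi(t)}\|\le\rho_2 .
\end{equation}
In particular each cluster of $q$ is matched with equally many nearby points of $q'$, and $L(q')\ge\nu(q)$.

Next take a cluster of $q$ that contains neither $0$ nor $\frac12$. Restrict a polynomial of degree at most two to the $\rho_1/2$-neighbourhood of the cluster, extend it evenly, and convolve. In this way we obtain a test function which, up to $O(N^{-\infty})$, equals any prescribed such polynomial near the cluster and vanishes near all other clusters. This remains valid for $|{\rm Im}\,x|\le1/K$. We call these test functions \emph{local}. By \eqref{matched},
\begin{equation}\label{moments}
\text{the first two moments of $q$ and $q'$ in the cluster agree up to }O(N^{-1/4}).
\end{equation}
For an isolated time, \eqref{perm} therefore holds with $O(N^{-1/4})$ in place of $\rho_2$.

By \eqref{eom} and \eqref{perm}, the indices $\pi(t-1),\pi(t),\pi(t+1)$, with the appropriate signs, satisfy the third inequality in \eqref{rel}. Call $t$ an \emph{anchor} if these three times are isolated and the inequality is one of the excluded cases. At an anchor, $q'$ agrees with some $\gamma q$, $\gamma\in\cG$, up to $O(N^{-1/4})$ at two consecutive isolated times. There are at most $2L(q)$ crowded times, and each index lies in three triples. Hence at most $9L(q)$ times fail to be anchors.

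\begin{claim}\label{count}
An orbit $q$ is matched with at most $N^{C\eps}\lambda^{C\eps L(q)}$ orbits $q'$.
\end{claim}

\begin{proof}
Divide the period of $q'$ into blocks of length $p$. At most $9L(q)/p+1$ blocks contain no anchor. On each of these, $q'$ is determined up to $C\rho_2\lambda_+^p=o(1)$ by two signed indices in \eqref{perm}.

On a block with an anchor, and on the following block, $q'$ stays within $CN^{-1/4}\lambda_+^{2p}\ll\rho_2$ of some $\gamma q$. At an anchor of the following block, isolation restores the accuracy $O(N^{-1/4})$ with the same $\gamma$. So a single $\gamma$ describes a whole run of blocks with anchors.

These data determine $q'$ up to $o(1)$ at all times, and hence exactly. Their number is at most $(Cn)^{C(1+L(q)/p)}$, and $n\le\lambda^{3\eps p}$.
\end{proof}

We can now discard two classes of matched pairs. If $L(q)\ge n/10$, we use $P(q')\le\lambda^{\eps n}P(q)$. By claims \ref{large} and \ref{count} these pairs contribute $O(N^{-\infty})$ to \eqref{surv}.

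If $\nu(q)>(1+C_1\eps)H$, then $L(q)$ and $L(q')$ both exceed this bound. We use $(P(q)P(q'))^{1/2}\le P(q)+P(q')$ and the symmetry of \eqref{matched}. These pairs contribute at most
\[
N^{C\eps}\sum_{l>(1+C_1\eps)H}\lambda^{-(1-C\eps)l},
\]
which is $O(N^{-1-\eps})$ for a suitable absolute constant $C_1$. The next section shows that no other pairs occur in \eqref{surv}.

\section{Classification of the surviving pairs}\label{classify}

\begin{claim}\label{class}
Let $(q,q')$ be matched and not oscillatory on the scale $h_1$. If
\begin{equation}\label{good}
L(q)<n/10,\qquad\nu(q)\le(1+C_1\eps)H,
\end{equation}
then $\Theta(q,q')=0$.
\end{claim}

\begin{proof}
\emph{Step 1: nothing is counted twice.} If $\gamma\ne1$ and $\gamma q$ is within $\rho_1/2$ of $q$ at $j$ times, then $\nu(q)\ge j/2-1$. So $q$ has trivial stabilizer in $\cG$. The same is true of every partner $q^*$, because its points $\|q^*_t\|$ are a rearrangement of those of $q$ up to $O(\ell)$.

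A non-zero weight $W$ produces $0.8H-O(1)$ disjoint pairs $\{j,c-j\}$, each contained in one cluster. Consider two non-zero weights. If their values of $c$ differ, the two systems of pairs form paths and cycles of length at least four, so $\nu(q)\ge1.2H-O(1)$. If $c$ is the same, then $\nu(q)\ge1.6H-O(1)$ unless the stretches overlap and $\omega$ is the same. Here we use that a pair which occurs with both signs lies in the cluster of $0$ or $\frac12$. By \eqref{good}, all non-zero weights therefore belong to a single encounter, with a single partner $q^*$.

This partner is not in $\cG q$. Indeed, on an arc of length about $n/2$ or more, $q^*$ is close to $q$ or to $\hat q$. So $q^*\in\cG q$ would imply $q^*=q$ or $q^*=\hat q$. In the first case $y$ is small on the whole inner arc, and $u=O(\ell^2)$ by \eqref{shift}. The former is impossible for $W^-$ and $W^0$ by \eqref{good}, and the latter is impossible for $W^+$. The second case is symmetric.

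Hence $\Theta=0$ if $q'\in\cG q$. From now on let $q'\notin\cG q$. We have to find an encounter with $q'\in\cG q^*$ whose weights add up to one.

\emph{Step 2: two crowded tails.} By \eqref{good} there is an anchor. After applying an element of $\cG$ to $q'$, the difference $D=q'-q$ is $O(N^{-1/4})$ at two consecutive isolated times. Let $J$ be the maximal interval around them on which $|D|\le N^{-\eps}$. Since $q'\ne q$, it has fewer than $n$ elements.

Let $t\in J$ be isolated, with $|D_t|\ge\min(|D_{t-1}|,|D_{t+1}|)$. For a local linear test function, \eqref{deriv} equals $D_t+O(N^{-\infty})$. By \eqref{stable} the pair would be oscillatory if $|D_t|\ge N^{-1+30\eps}$. This has two consequences. First, $|D|<N^{-1+30\eps}$ at the two isolated times. Second, all times in $J$ with $|D_t|\ge N^{-1+30\eps}$ are crowded. These times form two disjoint intervals $J_-$ and $J_+$ at the two ends of $J$, each of length at least $(1-C\eps)H$.

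Call a cluster \emph{regular} if it consists of exactly two times from $J_-\cup J_+$. Suppose that a cluster has size $k\ge2$ and contains $j$ such times. Then $k-1-j/2$ is zero if the cluster is regular, and at least $k/6$ otherwise. Summing over clusters and using \eqref{good}, we conclude:
\begin{equation}\label{irreg}
\text{only $O(\eps H)$ crowded times lie outside regular clusters.}
\end{equation}

\emph{Step 3: the tails are mirror images.} By \eqref{irreg} there are consecutive times $t,t+1\in J_+$ in regular clusters with $|D_t|\ge N^{-C\eps}$. Let $t'\in J$ be the other time in the cluster of $t$, so that $q_t\approx\omega q_{t'}$ for a sign $\omega$. The two points of $q'$ in this cluster are $q'_t$ and $\omega q'_{t'}$. Hence \eqref{moments} gives
\begin{equation}\label{two}
D_t+\omega D_{t'}=O(N^{-1/4}),\qquad D_t\,(q'_t-\omega q_{t'})=O(N^{-1/4}).
\end{equation}

Near the outer ends of the tails, $D$ has constant sign and changes by a factor close to $\lambda$ per step. The first equation therefore shows that $t'\in J_-$. Applied to $t+1$, it shows that the companion of $t+1$ is $t'-1$, with the same sign $\omega$.

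Put $t^*=t'+n$, $c=t+t^*$ and $\hat q_j=\omega q_{c-j}$. By the second equation in \eqref{two}, $\hat D=q'-\hat q$ is at most $N^{-1/5}$ in modulus at the times $t$ and $t+1$.

\emph{Step 4: $q'$ is a partner of $q$.} We show that $|\hat D|\le N^{-\eps}$ on all of $[t,t^*]$. Otherwise there would be at least $H/6$ times $j$ in this interval with $N^{-1/5}<|\hat D_j|\le N^{-\eps}$. For each of them $c-j$ is crowded, since isolated points are matched up to $O(N^{-1/4})$. But the interval $[t,t^*]$ is invariant under $j\mapsto c-j$. By \eqref{irreg} and the choice of $t$, it contains only $O(\eps H)$ crowded times. This is a contradiction.

Thus $q'$ is close to $\hat q$ on the inner arc and to $q$ on the outer arc. Let $I$ be the maximal interval around $t$ on which $y=q-\hat q=\hat D-D$ satisfies $|y|\le\rho_1/2$. It does not reach a fold. If it did, then by symmetry $y$ would be small on a whole arc, and we would have $q'=q$ or $q'=\hat q$. So $I$ is an encounter that ends on both sides, and $q'$ is its partner $q^*$.

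\emph{Step 5: the encounter is close.} Let $\eta=r_{t_1}$ be the minimum of $r_j$ on $I$. Following $D$ and $\hat D$ backwards from $t$ for $H/10$ steps gives $\eta\le N^{-1/11}$. At $t_1$ we have $|s|\asymp|u|\asymp\eta$, so $|\Delta S|\asymp\eta^2$ by \eqref{dS}.

All times in $I$ are crowded. By \eqref{irreg} there is a time $t_2\in I$, within $O(\eps H)$ of $t_1$, whose cluster is exactly $\{t_2,t_2^*\}$. Take the local test function $(x-x_0)^2$, where $x_0$ is the midpoint of this cluster. We have $r_{t_2}\le N^{C\eps}\eta$. By \eqref{shift} and \eqref{dS}, evaluated at $t_2$,
\[
\partial_f\Delta S=\tfrac12\big[(y-2u/\Lambda)^2-y^2\big]+O(r_{t_2}^3)+O(N^{-\infty})=-\frac2\Lambda\,\Delta S+o(\eta^2)+O(N^{-\infty}).
\]

Suppose that $\eta^2\ge N^{-0.99}$. Then this derivative is of size $\eta^2$. Eq.~\eqref{exact} and the formula for the gradient at $\tilde q$ also hold for complex kicks, and they give $\Delta S=O(r_{t_1}^2)$ there. By \eqref{stable}, $\Delta S=O(N^{4\eps}\eta^2)$ on $\cD(V,N^{-6\eps})$. By Cauchy's estimate, $\partial_f\Delta S$ varies only by $O(N^{16\eps}h_1\eta^2)=o(\eta^2)$ on $\cD(V,h_1)$. The pair would then be oscillatory.

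Hence $\eta^2<N^{-0.99}$ and $\Delta S=o(\ell^2)$. By \eqref{dS}, $s_ju_j=o(\ell^2)$ at all times in $I$ with $r_j\le\ell^{3/4}$. We reduce $c$ modulo $n$. This may exchange the two arcs, which replaces $q^*$ by its reflection and leaves $\cG q^*$ unchanged. By \eqref{one} the weights of the encounter add up to one, and by step 1 there are no other non-zero weights. Therefore $\Theta=0$.
\end{proof}

This proves \eqref{rest}, and with it the theorem.

\appendix
\section{Equidistribution of the spin precession}

Here we prove claim \ref{sumrule}. Since $\check d_I^{-1}$ is the product of the $g(q_t)$ in reverse order, $\cQ-\langle\cQ\rangle$ is a combination of matrix elements of three unitary cocycles. These are $X\mapsto gXg^{-1}$ and $X\mapsto g^{-1}Xg$ on traceless matrices, and $X\mapsto gXg$ on all $2\times2$ matrices. Each has the form $G(x)=\exp(\ui\,{\sf b}(x))$, where ${\sf b}(x)$ is, up to sign, the commutator or the anticommutator with $\vsig\cdot\vB(x)$.

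We begin with the linear map $A(x_0,x_1)=(x_1,4x_1-x_0)$.

\begin{claim}\label{nosol}
Assume {\rm(B)}, and let $|\alpha|=1$. Then the equation
\begin{equation}\label{cohom}
X(Az)=\alpha\,G(x_1)X(z),\qquad z=(x_0,x_1),
\end{equation}
has no non-zero solution $X\in L^2(\T^2)$.
\end{claim}

\begin{proof}
The first part is the usual regularity argument for cohomological equations, carried out in the complex domain. Let $k_0$ be the degree of $\vB$. Let $e_s=(\lambda,1)$ and $e_u=(1,\lambda)$ be the eigenvectors of $A$, and let $G_j$ be the product of the cocycle over $j$ steps. Iterating \eqref{cohom} and using the continuity of translations in $L^2$, we get
\[
X(z+ae_s)=\lim_{j\to\infty}G_j(z+ae_s)^{-1}G_j(z)\,X(z).
\]
The limit matrix is entire in $a$. We have $\|G(x+\ui y)^{\pm1}\|\le\exp(C\sinh2\pi k_0|y|)$. For $a=\pm\ui y$, $y>0$, the limit is therefore bounded by
\[
M(y)=\exp\big(C\exp(2\pi k_0y)\big).
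\]
Taking Fourier coefficients gives $|\hat X(k)|\le CM(y)\exp(-2\pi y|k\cdot e_s|)$. Backward iteration gives the same bound with $e_u$. Consequently $X$ is entire, and it is $O(M(y+1))$ at points whose imaginary part is $ae_s+a'e_u$ with $|a|+|a'|\le y$.

Both $(2,1)$ and $(1,2)$ have this form with $|a|+|a'|=3/(1+\lambda)<0.64$. For real $c$ put
\[
X_0(x)=X(2x+c,x),\qquad X_1(x)=X(x,2x-c).
\]
Then $X_1=\alpha GX_0$. As functions of $v=\ee(-x)$, both satisfy $\log|X_i|\le C|v|^{0.64k_0}$ for large $|v|$.

The non-zero eigenvalues of ${\sf b}$ are $\pm2\mu$, where $\mu=(\vB\cdot\vB)^{1/2}$. For large $|v|$ the function $\mu$ is holomorphic and asymptotic to a non-zero multiple of $v^{k_0}$. The corresponding spectral projections $\Pi_\pm$ are holomorphic and bounded there, and
\[
\Pi_\pm X_1=\alpha\exp(\pm2\ui\mu)\,\Pi_\pm X_0 .
\]
Suppose that an entry of $\Pi_\pm X_0$ does not vanish identically. By Jensen's formula, the mean of $\big|\log|\cdot|\big|$ over $|v|=R$ is $O(R^{0.64k_0})$ for this entry and for the corresponding entry of $\Pi_\pm X_1$. For their quotient, however, this mean is of order $R^{k_0}$. This contradiction shows that $\Pi_\pm X_0=0$.

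By analytic continuation, and since $c$ is arbitrary, ${\sf b}(x_1)X(z)=0$ everywhere. Thus $X\circ A=\alpha X$, and $X$ is constant because $A$ is mixing. By (B), $X$ then commutes with all three Pauli matrices and is traceless, or it anticommutes with all three. In either case $X=0$.
\end{proof}

We now use standard facts from the thermodynamic formalism \cite{Bowen,PP}. By structural stability all our maps are coded by the same mixing subshift. The area measure becomes the Gibbs measure of a H\"older potential. This potential and the cocycle depend continuously on $V$ in a fixed H\"older norm, and after a H\"older change of gauge they depend only on future symbols.

The normalized transfer operator, twisted by a unitary cocycle, has spectral radius at most one and essential spectral radius less than one. An eigenvalue of modulus one would give a non-zero bounded solution of the cohomological equation \cite[ch.~4 and 8]{PP}. By claim \ref{nosol}, the three twisted operators have spectral radius less than one for $V=0$. The untwisted operator has a spectral gap. Both properties persist uniformly for small $\kappa$.

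Let $f_1$ and $f_2$ be Lipschitz functions of finite trajectory segments before and after an interval $I$. Up to exponentially small errors, we may replace them by functions of the symbols that reach at most $|I|/3$ steps into $I$. The spectral bounds, applied to the middle third, then give
\begin{equation}\label{mix}
\int f_1\,\cQ(d_I,\check d_I)\,f_2=\langle\cQ\rangle\int f_1\int f_2+O\big(\|f_1\|_{\rm Lip}\|f_2\|_{\rm Lip}\,\theta^{|I|}\big)
\end{equation}
with a fixed $\theta<1$. For $|I|\ge n/4$ we have $\theta^{|I|}=O(N^{-\infty})$. Eq.~\eqref{sr2} follows on approximating $f$ by a trigonometric polynomial of degree $N^C$.

For \eqref{sr1} write $z_t=(x_t,x_{t+1})$, and let $\delta_\eta$ be a smooth approximate identity on $\T^2$ of width $\eta=N^{-30}$. A trajectory with $|z_n-z_0|\le\eta$ stays within $O(\eta)$ of a unique orbit $q$, by the convexity of $\Phi_m$. Near $q$ the map $z_0\mapsto z_n-z_0$ is a diffeomorphism onto a neighbourhood of the support of $\delta_\eta$, with Jacobian $P(q)^{-1}(1+O(\eta))$. The left-hand side of \eqref{sr1} therefore equals
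\[
\int\delta_\eta(z_n-z_0)\,f\,\cQ(d_I,\check d_I)\,\ud z_0+O(N^{-10}).
\]
Expand $\delta_\eta$ in a Fourier series and apply \eqref{mix} with $f_1=f\,\ee(-k\cdot z_0)$ and $f_2=\ee(k\cdot z_n)$. Only $k=0$ contributes to the main term, and \eqref{sr1} follows.

\begin{thebibliography}{99}
\small
\bibitem{BGS} O. Bohigas, M.-J. Giannoni and C. Schmit, Phys. Rev. Lett. {\bf52} (1984) 1.
\bibitem{KMM} S. Keppeler, J. Marklof and F. Mezzadri, Quantum cat maps with spin 1/2, arXiv:nlin/0012012.
\bibitem{HO} J. H. Hannay and A. M. Ozorio de Almeida, J. Phys. A {\bf17} (1984) 3429.
\bibitem{Berry} M. V. Berry, Proc. R. Soc. Lond. A {\bf400} (1985) 229.
\bibitem{BK} J. Bolte and S. Keppeler, Semiclassical form factor for chaotic systems with spin 1/2, arXiv:chao-dyn/9909026.
\bibitem{SR} M. Sieber and K. Richter, Physica Scripta {\bf T90} (2001) 128.
\bibitem{Sp} D. Spehner, Spectral form factor of hyperbolic systems: leading off-diagonal approximation, arXiv:nlin/0303051.
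\bibitem{TR} M. Turek and K. Richter, Leading off-diagonal contribution to the spectral form factor of chaotic quantum systems, arXiv:nlin/0303053.
\bibitem{Mu} S. M\"uller, Classical basis for quantum spectral fluctuations in hyperbolic systems, arXiv:nlin/0303050.
\bibitem{BSW} G. Berkolaiko, H. Schanz and R. S. Whitney, Phys. Rev. Lett. {\bf88} (2002) 104101.
\bibitem{BH} J. Bolte and J. Harrison, J. Phys. A {\bf36} (2003) L433.
\bibitem{Heu} S. Heusler, The topology of the off-diagonal terms of the semiclassical form factor, arXiv:nlin/0103007.
\bibitem{MHBHA} S. M\"uller, S. Heusler, P. Braun, F. Haake and A. Altland, Phys. Rev. E {\bf72} (2005) 046207.
\bibitem{Braun} P. Braun, Beyond the Heisenberg time: semiclassical treatment of spectral correlations in chaotic systems with spin 1/2, arXiv:1110.4567.
\bibitem{HK} H. M. Huynh and M. Kunze, Partner orbits and action differences on compact factors of the hyperbolic plane. Part I, arXiv:1501.04285.
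\bibitem{Faure} F. Faure, Semi-classical formula beyond the Ehrenfest time in quantum chaos. (I) Trace formula, arXiv:nlin/0610004.
\bibitem{Gos} L. Gossart, Flat traces for a random partially hyperbolic map, arXiv:2006.14753.
\bibitem{Moy1} J. Moy, A long time Gutzwiller trace formula for perturbations of Schr\"odinger operators near Anosov energy levels, arXiv:2610.09046.
\bibitem{Moy2} J. Moy, Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels, arXiv:2610.09869.
\bibitem{GO} B. Gutkin and V. Al. Osipov, Counting of Sieber--Richter pairs of periodic orbits, arXiv:1109.3329.
\bibitem{BdM} M. Basilio de Matos and A. M. Ozorio de Almeida, Ann. Phys. {\bf237} (1995) 46.
\bibitem{MM} R. S. MacKay and J. D. Meiss, Phys. Lett. A {\bf98} (1983) 92.
\bibitem{Kea} J. P. Keating, Nonlinearity {\bf4} (1991) 309.
\bibitem{Bowen} R. Bowen, {\it Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}, Lecture Notes in Mathematics 470, Springer, 1975.
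\bibitem{PP} W. Parry and M. Pollicott, {\it Zeta Functions and the Periodic Orbit Structure of Hyperbolic Dynamics}, Ast\'erisque 187--188 (1990).
\end{thebibliography}

\end{document}
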